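\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb,mathtools,mathrsfs,esint}
\usepackage[hidelinks]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\bbS}{\mathbb{S}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\calM}{\mathcal{M}}
\newcommand{\calB}{\mathcal{B}}
\newcommand{\calR}{\mathcal{R}}
\newcommand{\vep}{\varepsilon}
\newcommand{\vphi}{\varphi}
\newcommand{\pp}{\partial}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\rest}{\,\llcorner\,}
\newcommand{\Evep}{\widetilde{E}_{\vep}}
\newcommand{\tu}{\tilde u}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\vol}{vol}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
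\newtheorem*{theoremA}{Theorem A}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title{The possible densities of limits of the parabolic Ginzburg-Landau equation on closed manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
On a closed Riemannian manifold of dimension $N\ge3$, the concentrated part of the limiting energy of the parabolic Ginzburg-Landau equation is a Brakke flow of codimension $2$. We determine which values its density $\pi\theta$ can take, given the multiplicity $d$ of the limiting Jacobian. Almost everywhere, $\theta\in\{2\}\cup[4,\infty)$ if $d=0$, $\theta\in\{1\}\cup[3,\infty)$ if $d=1$, and $\theta\in[d,\infty)$ if $d\ge2$. Each of these values persists for a positive time along a smooth mean curvature flow, for suitable solutions on round spheres, flat tori and $\R^N$. In particular the limiting flow need not be integral. We also find the sharp threshold in the clearing out theorem.
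\end{abstract}

\section{Introduction}

In this paper we determine the possible densities of the Brakke flows produced by the parabolic Ginzburg-Landau equation. Let $(M,g)$ be a closed Riemannian manifold of dimension $N\ge3$. We consider complex-valued solutions of
\begin{equation}\label{PGL}\tag*{$\mathrm{(PGL)}_\vep$}
\pp_tu_\vep=\Delta u_\vep+\vep^{-2}u_\vep(1-|u_\vep|^2)\quad\text{on }M\times(0,\infty)
\end{equation}
whose initial data satisfy
\begin{equation}\label{H0}\tag{$\mathrm{H}_0$}
\int_Me_\vep(u_\vep^0)\le M_0|\log\vep|,
\end{equation}
where $e_\vep(u)=\frac12|\nabla u|^2+V_\vep(u)$ and $V_\vep(u)=(1-|u|^2)^2/(4\vep^2)$. The normalized energy measures are $\mu_\vep^t=|\log\vep|^{-1}e_\vep(u_\vep(\cdot,t))\vol_g$.

For well-prepared data, Jerrard and Soner \cite{JS1} and Lin \cite{Lin} showed that the energy follows a mean curvature flow while that flow is smooth. Ambrosio and Soner \cite{AS} went past singularities under a lower density hypothesis. Bethuel, Orlandi and Smets \cite{BOS} removed both restrictions in $\R^N$, and Colinet \cite{Col} proved their theorem on closed manifolds in the following form.

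\begin{theoremA}[{\cite[Theorem 1.1]{Col}}]
Along a subsequence, for every $t>0$,
\[
\mu_\vep^t\rightharpoonup\mu_*^t=\tfrac12|\nabla\Phi_*|^2\calH^N+\nu_*^t,\qquad
\nu_*^t=\Theta_*(\cdot,t)\calH^{N-2}\rest\Sigma^t,
\]
where $\Phi_*$ solves the heat equation and $\{\nu_*^t\}$ is a Brakke flow. There is a positive function $\eta$ such that, for almost every $t$, the set $\Sigma^t$ is $(N-2)$-rectifiable and $\Theta_*(\cdot,t)\ge\eta(t)$ at $\calH^{N-2}$-almost every point of $\Sigma^t$.
\end{theoremA}

The function $\eta$ is not explicit, and Theorem A does not say whether $\Theta_*/\pi$ is an integer. For stationary solutions, Pigati and Stern \cite{PS} proved that $\Theta_*/\pi\in\{1\}\cup[2,\infty)$. They remarked that a parabolic version, including a sharp clearing out theorem, seemed likely to hold. They also realized all these values in a Euclidean ball by rescaling the helical solutions of D\'avila, del Pino, Medina and Rodiac \cite{DDMR}. As noted in \cite{PPS}, integrality should therefore not be expected. Those examples, however, are restrictions of entire solutions of infinite energy, so they do not decide the question for the initial value problem under \eqref{H0}, either on a closed manifold or on $\R^N$.

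We prove the parabolic statement in a finer form which takes account of the vorticity. Let $Ju=\frac12\dd(u\times\dd u)$ be the Jacobian. By Lemma \ref{Jac}, along a further subsequence $Ju_\vep(\cdot,t)$ converges for every $t$ to a limit $J^t$, which is $\pi$ times an integral cycle and satisfies $|J^t|\le\mu_*^t$. Hence
\[
|J^t|=\pi\,d_*(\cdot,t)\,\calH^{N-2}\rest\Sigma^t,\qquad d_*(x,t)\in\{0,1,2,\dots\}.
\]
Define
\[
\calD_0=\{2\}\cup[4,\infty),\qquad\calD_1=\{1\}\cup[3,\infty),\qquad\calD_d=[d,\infty)\quad(d\ge2).
\]

\begin{theorem}\label{Main}
In the setting of Theorem A, for almost every $t>0$ and $\calH^{N-2}$-almost every $x\in\Sigma^t$,
\[
\Theta_*(x,t)/\pi\in\calD_{d_*(x,t)}.
\]
In particular $\Theta_*(x,t)\in\{\pi\}\cup[2\pi,\infty)$, and Theorem A holds with $\eta\equiv\pi$.
\end{theorem}

The dependence on $d_*$ is additional information even for stationary solutions. For example, a sheet that is invisible to the Jacobian cannot have density strictly between $2\pi$ and $4\pi$. Our second result shows that no value can be removed from any of the sets $\calD_d$, in any dimension.

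\begin{theorem}\label{Examples}
Let $N\ge3$ and let $M$ be the round sphere $\bbS^N$, a rectangular flat torus, or $\R^N$. There are $T>0$ and two disjoint smooth mean curvature flows $\Gamma^t$, $\widehat\Gamma^t$, $0\le t\le T$, of closed submanifolds of codimension $2$, with the following property. For every integer $d\ge0$ and every $\theta\in\calD_d$ there is a sequence of solutions of \ref{PGL}, satisfying \eqref{H0} for some $M_0$, such that for all $t\in[0,T]$
\begin{align*}
\mu_*^t&=\pi\theta\,\calH^{N-2}\rest\Gamma^t+\pi d\,\calH^{N-2}\rest\widehat\Gamma^t,\\
|J^t|&=\pi d\,\calH^{N-2}\rest(\Gamma^t\cup\widehat\Gamma^t).
\end{align*}
In particular, the Brakke flows of \cite{BOS} and \cite{Col} need not be integral.
\end{theorem}

In $\R^3$ the two flows are shrinking circles. The second one serves only to cancel the degree of the first. The construction uses the symmetry of $M$, and we do not know whether non-integer densities occur for every metric.

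The proof of Theorem \ref{Main} rests on an idea of Pigati and Stern \cite{PS}. One computes the density from the vortices in a typical two-dimensional slice, and then uses the monotonicity formula to compare the energy lost between two scales with the potential energy of the vortex cores. The following points require other arguments here.
\begin{itemize}
\item At a fixed time, $u_\vep$ solves the elliptic equation only up to the term $\pp_tu_\vep$, which is controlled only in $L^2$. The elliptic clearing out and regularity theorems are therefore unavailable. We use parabolic clearing out once, to bound the volume of the cores. After that we rely on a Littlewood-Paley estimate and on Allard's constancy lemma \cite{All}, applied at all scales.
\item We run the comparison on each cluster of vortices separately. This is what produces the sets $\calD_d$.
\item For Theorem \ref{Examples} we use initial data modelled on the double helices of \cite{DDMR}. The two strands must stay within a power of $\vep$ of each other for a time of order one, while the whole helix moves. We do not track them. Instead, a winding number argument shows that in a suitable two-parameter family of solutions they cannot always separate. Topological arguments for Ginzburg-Landau sublevel sets appear in \cite{AB}, and are combined with the heat flow in \cite{CJS}.
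\end{itemize}

Finally, Theorem \ref{Main} gives the sharp constant in the clearing out theorem \cite[Theorem 1.2]{Col} at any fixed small scale. The weighted energy $\Evep$ is recalled in \eqref{weighted}.

\begin{theorem}\label{Clearing}
For each $\eta<\frac14$ there is $R_0=R_0(M,g,M_0,\eta)>0$ with the following property. Given $\sigma\in(0,1)$, $T>0$ and $0<R<\min\{R_0,\sqrt T\}$, there is $\vep_0>0$ such that every solution of \ref{PGL} with \eqref{H0} and $\vep<\vep_0$ satisfies, for all $x\in M$,
\[
\Evep((x,T),R)\le\eta|\log\vep|\quad\Longrightarrow\quad|u_\vep(x,T)|\ge1-\sigma.
\]
On the round sphere this statement fails for every $\eta>\frac14$.
\end{theorem}

Unlike in \cite{Col}, $\vep_0$ is allowed to depend on $R$. Section \ref{Sec:Overview} reduces Theorem \ref{Main} to a statement without time dependence, which is proved in Section \ref{Sec:Slices}. Theorems \ref{Clearing} and \ref{Examples} are proved in Sections \ref{Sec:Limit} and \ref{Sec:Examples}.

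\section{Preliminaries}\label{Sec:Prelim}

Throughout,
\[
k=N-2,\qquad L=|\log\vep|.
\]
The parameter $\vep$ runs over a sequence tending to $0$, and $o(\cdot)$ refers to this limit. We usually write $u,e,V$ for $u_\vep,e_\vep(u_\vep),V_\vep(u_\vep)$. Discs in $\R^2=\C$ are denoted $D_r(a)$, balls in $\R^k$ are denoted $B_r(y)$, and geodesic balls are denoted $B^g_r(p)$. The volume of $B_1\subset\R^k$ is $\omega_k$. We fix $\zeta\in C_c^\infty(D_2)$ with $0\le\zeta\le1$ and $\zeta=1$ on $D_1$.

We set $ju=u\times\dd u$. Fix a smooth function $\tau$ equal to $1$ near $0$ and to $1/s$ for $s\ge\frac12$, and put $\tu=\tau(|u|)u$. For bounded $u$,
\begin{equation}\label{trunc}
|j\tu-ju|\le C\bigl|1-|u|^2\bigr||\nabla u|,\qquad|J\tu|\le C|\nabla u|^2\,1_{\{|u|\le1/2\}}.
\end{equation}
In particular $\|j\tu-ju\|_{L^1}\le C\vep L$ when the energy is $O(L)$.

As in \cite{Col}, let $\dist_+$ be a truncation of the distance which agrees with it for nearby points and satisfies $c\dist\le\dist_+\le2\dist$. For $z=(x,t)$ and $0<R\le\sqrt t$ set
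\begin{equation}\label{weighted}
\Evep(z,R)=\frac{R^2}{(4\pi R^2)^{N/2}}\int_M\exp\Bigl(-\frac{\dist_+(\cdot,x)^2}{4R^2}\Bigr)\,e(\cdot,t-R^2).
\end{equation}
Let $\widetilde E_*(z,R)$ be the same integral taken against $\mu_*^{t-R^2}$. Besides Theorem A we use the following known results.

\begin{enumerate}
\item[(P1)] \emph{Monotonicity} \cite[Proposition 3.5]{Col}. There are constants $C_1,C_2$ such that $e^{C_2R}\Evep(z,R)+C_1M_0LR$ is non-decreasing in $R$ for $0<R<\min\{1,\sqrt t\}$. The same is then true of $\mathscr G(z,R)=e^{C_2R}\widetilde E_*(z,R)+C_1M_0R$. The parabolic density $\Theta^P(z)=\lim_{R\to0}\mathscr G(z,R)$ is upper semicontinuous \cite[Lemma 7.7]{Col}.

\item[(P2)] \emph{Clearing out} \cite[Theorem 1.2]{Col}. Given $\sigma\in(0,1)$ and $T>0$, there are $\eta_\sigma,R_\sigma>0$ such that, for small $\vep$ and $\sqrt{2\vep}<R<\min\{R_\sigma,\sqrt T\}$, the bound $\Evep((x,T),R)\le\eta_\sigma L$ implies $|u(x,T)|\ge1-\sigma$. By translation in time, the same constants work at all later times.

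\item[(P3)] \emph{Compactness of Jacobians} \cite{JS2}. Let $U_\vep$ be complex-valued maps on a Riemannian manifold, with energy $O(L)$. Then $JU_\vep$ is locally precompact in the dual of the compactly supported Lipschitz forms. Each limit $J$ is a closed $2$-form with measure coefficients, and in an oriented chart $J/\pi$ is dual to an integer multiplicity rectifiable cycle of codimension $2$. Moreover $|J|\le\mu$ if the normalized energies converge to $\mu$. (The Euclidean statement is applied in almost isometric charts.)

\item[(P4)] \emph{Ball growth} \cite{Jer,San}, \cite[Theorem 4.2]{SS2}. A finite family of closed discs whose radii sum to $r_0$ is covered by families $\calB(r)$, $r\ge r_0$, of disjoint closed discs whose radii sum to $r$, obtained as follows. Discs that meet are replaced by a single disc containing them, whose radius is the sum of theirs. Between these finitely many mergers, all discs are dilated about their centres by a common factor. In particular, if $r_1<r_2$, the concentric dilate by $r_2/r_1$ of a disc of $\calB(r_1)$ lies in a disc of $\calB(r_2)$.
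\end{enumerate}

We also use the standard bounds $|u|\le3$ and $|\nabla u|\le C/\vep$ for $t\ge\vep^2$. Applying (P1) at the point $(x,t+r^2)$ gives, for each $t_1>0$,
\begin{equation}\label{upper}
\int_{B^g_r(x)}e(\cdot,t)\le C(t_1)\,r^kL\qquad(x\in M,\ r>0,\ t\ge t_1).
\end{equation}

\section{Toolbox}\label{Sec:Toolbox}

For a solution of \ref{PGL} and a Lipschitz function $\phi(x,t)$ we have
\begin{equation}\label{local}
\frac{\dd}{\dd t}\int\phi e=\int\bigl(e\,\pp_t\phi-\phi|\pp_tu|^2-\pp_tu\cdot\nabla_{\nabla\phi}u\bigr).
\end{equation}
Thus the energy decreases and $\iint|\pp_tu|^2\le M_0L$.

For any smooth map $u$, put $f=\Delta u+\vep^{-2}u(1-|u|^2)$ and $S=e\,g-\dd u\otimes\dd u$. Then $\dv S=-f\cdot\dd u$, that is,
\begin{equation}\label{stress}
\int S:\nabla Z=\int f\cdot\nabla_Zu
\end{equation}
for compactly supported vector fields $Z$. We have $\operatorname{tr}S=ke+2V$, and the field $Z=\frac12\nabla\dist(\cdot,p)^2$ satisfies $\nabla Z=g+O(\dist^2)$. Integrating $\dv(SZ)$ over a small geodesic ball therefore gives
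\begin{equation}\label{mono}
r\frac{\dd}{\dd r}\Bigl(r^{-k}\int_{B^g_r(p)}e\Bigr)\ge r^{-k}\int_{B^g_r(p)}\bigl(2V-Cr^2e-r|f||\nabla u|\bigr).
\end{equation}

The first lemma is a parabolic form of a gradient bound from \cite{Smy}, which is also used in \cite{PS}.

\begin{lemma}\label{Grad}
For each $t_1>0$ we have $\vep^2|\nabla u|^2\le1-|u|^2+o(1)$ uniformly on $M\times[t_1,\infty)$.
\end{lemma}

\begin{proof}
Otherwise, rescaling by $\vep$ produces a solution on $\R^N\times\R$, with parameter $1$ and $|u|\le3$, for which $P=|\nabla u|^2-1+|u|^2$ is positive somewhere. The class of entire solutions with $|u|\le 3$ is translation invariant and compact in $C^\infty_{\rm loc}$. We may therefore assume that $P$ attains a positive maximum at the origin. Since $(\pp_t-\Delta)|\nabla u|^2\le2(1-|u|^2)|\nabla u|^2$ and $(\pp_t-\Delta)|u|^2=2|u|^2(1-|u|^2)-2|\nabla u|^2$, we have
\[
(\pp_t-\Delta)P\le-2|u|^2P.
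\]
By the strong maximum principle $P$ is a positive constant for $t\le0$. Then $u=0$ there, so $P=-1$, a contradiction.
\end{proof}

The continuity in time of the limiting Jacobian is known in Euclidean domains, see \cite{SS1}. We include a short proof, which also applies when $M=\R^N$.

\begin{lemma}\label{Jac}
Along a subsequence, $Ju_\vep(\cdot,t)\to J^t$ in the sense of (P3), locally uniformly in $t\ge0$. The map $t\mapsto J^t$ is continuous.
\end{lemma}

\begin{proof}
By (P3) and the Arzel\`a-Ascoli argument, it is enough to show the following. If $s_\vep\le t_\vep$, $t_\vep-s_\vep\to0$, and the Jacobians at these times converge to $J^-$ and $J^+$, then $J^-=J^+$.

Fix $\delta>0$. On $M\times(-\delta,2\delta)$ let $U(x,s)=u(x,\ell(s))$, where $\ell=s_\vep$ for $s\le0$, $\ell=t_\vep$ for $s\ge\delta$, and $\ell$ is affine in between. The energy of $U$ is at most $(3\delta+(t_\vep-s_\vep)/\delta)M_0L$. So a subsequence of $JU$ converges to a closed form $\mathbf J$ of mass at most $3\delta M_0$. Let $\beta$ be a smooth $k$-form supported in a chart, and let $\psi\in C_c^\infty((-\delta,2\delta);[0,1])$ equal $1$ on $[0,\delta]$. The identity $\int\mathbf J\wedge\dd(\psi\beta)=0$ gives
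\[
\Bigl|\int_M(J^+-J^-)\wedge\beta\Bigr|\le C\delta M_0\|\dd\beta\|_\infty.
\]
Now let $\delta\to0$.
\end{proof}

Next we bound the volume of the vortex cores, adapting the covering argument of \cite{BBO}.

\begin{lemma}\label{Core}
For $0<t_1<t_2$ and small $\vep$,
\[
\int_{t_1}^{t_2}\vol\{x:|u(x,t)|\le\tfrac78\}\,\dd t\le C\vep^2.
\]
\end{lemma}

\begin{proof}
Let $\ell=\vep^{1/8}$ and
\[
\beta_t(x)=\ell^2|\pp_tu(x,t)|^2+\int_{t-\ell^2}^t|\pp_tu(x,s)|^2\dd s.
\]
Then $\int_{t_1}^{t_2}\!\int_M\beta_t\le2\ell^2M_0L$. Call $x$ exceptional at time $t$ if $\int_{B^g_r(x)}\beta_t\ge\ell r^k$ for some $r\in[\ell^2,\ell]$. By Vitali's covering lemma and \eqref{upper}, the exceptional points carry energy at most $CL\ell^{-1}\int_M\beta_t$. The integral of this quantity over $[t_1,t_2]$ is at most $C\ell L^2=o(1)$.

Let $x$ be non-exceptional with $|u(x,t)|\le\frac78$. We claim that
\begin{equation}\label{lower}
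\int_{B^g_r(x)}e(\cdot,t)\ge c\,r^kL\qquad\text{for }\ell^2\le r\le\ell.
\end{equation}
Put $R=r/(2\Lambda)$, with $\Lambda$ large and fixed. By (P2) with $\sigma=\frac1{10}$ we have $\Evep((x,t),R)>\eta_\sigma L$. By \eqref{upper} and the decay of the Gaussian, the complement of $B^g_{\Lambda R}(x)$ contributes at most $\eta_\sigma L/2$ if $\Lambda$ is large. So $B^g_{r/2}(x)$ has energy at least $2c\,r^kL$ at time $t-R^2$, for some $c>0$. Apply \eqref{local} to a cutoff between $B^g_{r/2}(x)$ and $B^g_r(x)$. The loss up to time $t$ is at most
\[
\ell r^k+Cr^{-1}(\ell r^k)^{1/2}(r^{k+2}L)^{1/2}=o(1)r^k.
\]
This proves \eqref{lower}.

Now integrate \eqref{mono} at time $t$, where $f=\pp_tu$, against $\dd r/r$ over $[5\ell^2,\ell]$. The two error terms are at most $C\ell^2L+C(\ell L)^{1/2}$, because $x$ is not exceptional. The left side integrates to at most $CL$, and the interval has logarithmic length comparable to $L$. Hence there is $r\in[\ell^2,\ell/5]$ with
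\[
\int_{B^g_{5r}(x)}V\le Cr^k\le\frac CL\int_{B^g_r(x)}e.
\]
By Vitali's lemma, the integral of $V(\cdot,t)$ over all such points $x$ is at most $C$. Since $V\ge c\vep^{-2}$ where $|u|\le\frac78$, the lemma follows.
\end{proof}

The last tool is Allard's strong constancy lemma \cite{All}. We recall the proof of the version we need.

\begin{lemma}\label{Allard}
For each $\delta>0$ there is $C_\delta$ with the following property. If $\rho\ge0$, $A$ and $b$ are smooth on $B_{4r}\subset\R^k$ and $\nabla\rho=\dv A+b$, then
\[
\int_{B_{2r}}\Bigl|\rho-\fint_{B_{2r}}\rho\Bigr|\le\delta\int_{B_{4r}}\rho+C_\delta\int_{B_{4r}}(|A|+r|b|).
\]
\end{lemma}

\begin{proof}
Take $r=1$. If the lemma fails, there is a sequence with $\int\rho_n=1$ and $A_n,b_n\to0$ in $L^1$, for which the left side is at least $\delta$. Let $\chi\in C_c^\infty(B_4;[0,1])$ equal $1$ on $B_2$. Then $\chi\rho_n=f_n+g_n$, where
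\[
f_n=\Delta^{-1}\dv\dv(\chi A_n),\qquad g_n=\Delta^{-1}\dv(\chi b_n-A_n\nabla\chi+\rho_n\nabla\chi).
\]
The sequence $g_n$ is precompact in $L^1_{\rm loc}$. The sequence $f_n$ tends to $0$ in distributions, and also in measure by the Calder\'on-Zygmund theorem. Since $f_n^-\le|g_n|$, we get $f_n^-\to0$ in $L^1_{\rm loc}$, and then $f_n\to0$ in $L^1_{\rm loc}$. Thus a subsequence of $\rho_n$ converges in $L^1(B_2)$. Its limit has zero gradient, a contradiction.
\end{proof}

\section{Overview of the proof of Theorem \ref{Main}}\label{Sec:Overview}

Write points of $\R^N$ as $(x,y)\in\R^2\times\R^k$, and put $J_xu=\pp_{x_1}u\times\pp_{x_2}u$.

\begin{definition}\label{Flat}
Let $\theta>0$ and let $d\ge0$ be an integer. A \emph{flat sequence of type $(d,\theta)$} consists of smooth maps $u_\vep$ and metrics $g_\vep$, defined on balls exhausting $\R^N$, such that on every compact set $g_\vep$ converges smoothly to the Euclidean metric and the following hold.
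\begin{enumerate}
\item[(F1)] $\vep^2|\nabla u|^2\le1-|u|^2+o(1)$ uniformly.
\item[(F2)] $f=\Delta_{g_\vep}u+\vep^{-2}u(1-|u|^2)$ satisfies $\int|f|^2=o(L)$.
\item[(F3)] The set $\{|u|\le\frac78\}$ has volume $O(\vep^2)$.
\item[(F4)] $e/L\to\pi\theta\,\delta_0\otimes\dd y$ and $J_xu\to\pi d\,\delta_0\otimes\dd y$ in distributions.
\end{enumerate}
\end{definition}

\begin{proposition}\label{Static}
If there is a flat sequence of type $(d,\theta)$, then $\theta\in\calD_d$.
\end{proposition}

\noindent{\it Reduction via rescaling:}

\begin{proof}[Proof of Theorem \ref{Main}, assuming Proposition \ref{Static}]
By Lemma \ref{Core}, the dissipation bound and Fatou's lemma, for almost every $t$ there is a subsequence along which
\[
\bigl(L^{-1}|\pp_tu(\cdot,t)|^2+\vep^{-2}1_{\{|u(\cdot,t)|\le7/8\}}\bigr)\vol_g
\]
converges to a finite measure $\lambda$. Fix such a time for which the last sentence of Theorem A holds. Then $\calH^k$-almost every $p\in\Sigma^t$ has the following properties. First, $\limsup_{r\to0}r^{-k}\lambda(B^g_r(p))<\infty$. Second, in suitable normal coordinates at $p$, the $k$-dimensional blow-ups of $\mu_*^t$ converge to $\Theta_*(p,t)\,\delta_0\otimes\dd y$. Third, those of the $\dd x^1\wedge\dd x^2$ component of $J^t$ converge to $\pi d_*(p,t)\,\delta_0\otimes\dd y$.

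Consider the maps $X\mapsto u(\exp_p(rX),t)$, with parameter $\vep/r$ and the rescaled metric. In this scaling $\int|f|^2$ becomes $r^{2-k}\int|\pp_tu|^2$, while the core volume divided by the square of the parameter is multiplied by $r^{-k}$. Let $r=r_\vep\to0$ slowly enough, and in particular with $|\log r|=o(L)$. Using Lemma \ref{Grad} for (F1), we obtain a flat sequence of type $(d_*(p,t),\Theta_*(p,t)/\pi)$.
\end{proof}

\noindent{\it Slices and clusters:}

\medskip
To prove Proposition \ref{Static}, we first show that a typical slice $\R^2\times\{y\}$ contains finitely many vortices, and that its energy is their logarithmic interaction energy up to $o(L)$. Vortices within a positive power of $\vep$ of one another form a cluster, and both $d$ and $\theta$ are sums over clusters.

Around a cluster of degree $d_I$, the energy drops by $\pi d_I^2$ per unit of $\log r$. By \eqref{mono} this drop is at least the integral of $2V$ over nearby slices, to which each vortex contributes at least $2\pi/5$. So no cluster has degree $0$, and a cluster of degree $\pm1$ cannot contain three vortices. To make this rigorous we must know that the nearby slices carry the same energy near the cluster as the given one.

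\section{Energy decompositions on slices}\label{Sec:Slices}

Fix a flat sequence of type $(d,\theta)$. By (F1) we have $|u|\le2$ and $|\nabla u|\le2/\vep$ on compact sets, for small $\vep$. We write $j\tu=(j_x,j_y)$ and set
\[
\xi(y)=\zeta\,j_x(\cdot,y)\in L^2(\R^2;\R^2),\qquad m(y)=\vep^{-2}\bigl|\{x\in D_3:|u(x,y)|\le\tfrac78\}\bigr|.
\]
Then $m$ is locally bounded in $L^1$, and $\int_{D_3}|J\tu|\,\dd x\le Cm(y)$ by \eqref{trunc}. The mixed derivatives $\pp_{y_l}j_x-\nabla_xj_{y_l}$ are components of $2J\tu$, and $\curl_xj_x=2J_x\tu$. Therefore
\begin{equation}\label{BV}
\Bigl|\nabla_y\int\phi\,J_x\tu\,\dd x\Bigr|\le C\|\nabla\phi\|_\infty\,m(y)\qquad\text{for }\phi\in C_c^\infty(D_3).
\end{equation}
We write $\calM h$ for the Hardy-Littlewood maximal function of $h1_{B_2}$ in $\R^k$.

\subsection{Negligible terms}

\begin{lemma}\label{Small}
On compact sets, $\int|\nabla_yu|^2$, $\int|j\tu-ju|^2$ and $\int\bigl|e-\frac12|j_x|^2\bigr|$ are $o(L)$.
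\end{lemma}

\begin{proof}
By (F4), $\int|x|e=o(L)$. Use \eqref{stress} with $Z=\chi\cdot(x,0)$, where $\chi\ge0$ is a cutoff. It gives
\[
\int\chi(2V+|\nabla_yu|^2)=\int\chi(2e-|\nabla_xu|^2)+o(L)=o(L).
\]
Hence $\int|1-|u|^2||\nabla u|^2\le C\int\sqrt V|\nabla u|=o(L)$. Next, multiply the identity
\[
\tfrac12\Delta|u|^2=|\nabla u|^2-\vep^{-2}|u|^2(1-|u|^2)+u\cdot f
\]
by $\chi^2(1-|u|^2)$ and integrate by parts. This gives $\int\chi^2|\nabla|u|^2|^2=o(L)$. The lemma follows from \eqref{trunc} and $|u|^2|\nabla u|^2=|ju|^2+\frac14|\nabla|u|^2|^2$.
\end{proof}

Let $\Pi$ be the orthogonal projection of $L^2(\R^2;\R^2)$ onto gradients, and define
\[
\calR(y)=\frac1L\Bigl(\|\Pi\xi(y)\|_{L^2}^2+\int_{D_3}\bigl(\bigl|e-\tfrac12|j_x|^2\bigr|+|x|e\bigr)(x,y)\,\dd x\Bigr).
\]

\begin{lemma}\label{Phase}
$\calR\to0$ in measure on $B_1$.
\end{lemma}

\begin{proof}
Only the first term remains to be treated. From $\dv_{g_\vep}(ju)=u\times f$, (F2), (F4) and Lemma \ref{Small} we obtain, on $\R^2\times B_2$,
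\[
\dv_x\xi=\dv_xh_1+\dv_yh_2+h_3,\qquad\nabla_y\xi=\nabla_xh_4+h_5+W.
\]
Here $\|h_i\|^2_{L^2}=o(L)$, and $W$ consists of components of $2\zeta J\tu$. Thus $\|W(\cdot,y)\|_{L^1}\le Cm(y)$ and $\|\vep W\|_{L^2(\R^2\times B_2)}\le C$.

Let $P_r$, for $r=\frac12,\frac14,\dots$, be smooth Littlewood-Paley projections in $x$ to frequencies of order $1/r$. Let $\|\cdot\|$ denote the norm of $L^2(\R^2)$, and put $H_r(y)=\|P_r(h_1,\dots,h_5,\vep W)(\cdot,y)\|$. Then $\sum_r\int_{B_2}H_r^2=o(L)$. Set $w_r(y)=P_r\Pi\xi(y)$. Bernstein's inequality gives $r\|P_rW\|\le Cm$, while $r\|P_rW\|\le H_r$ if $r<\vep$. So the second equation yields
\[
r\|\nabla_yw_r\|\le C\bigl(H_r+m\,1_{\{r\ge\vep\}}\bigr).
\]
Fix $\delta\in(0,1)$, and let $\bar w_r$ be the mollification of $w_r$ in $y$ at scale $\delta r$. On $B_1$,
\[
\|w_r-\bar w_r\|\le C\delta r\,\calM(\|\nabla_yw_r\|),\qquad\|\bar w_r\|\le Cr\|\dv_x\bar w_r\|\le C\delta^{-1}\calM H_r,
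\]
where the last step uses the first equation. There are $O(L)$ dyadic scales $r\ge\vep$, and the remaining low frequencies of $\xi$ are controlled by its $L^1$ norm. Summing squares,
\[
\|\Pi\xi(y)\|^2\le C\delta^2L\,(\calM m)^2+C\delta^{-2}\sum_r(\calM H_r)^2+C\|\xi(y)\|_{L^1}^2.
\]
The second term has integral $o(L)$ by the $L^2$ maximal theorem. So does the third, since the energy concentrates on $\{x=0\}$. Finally $|\{\calM m>\Lambda\}|\le C/\Lambda$. We conclude by choosing $\Lambda$ large and then $\delta$ small.
\end{proof}

\subsection{Comparison of nearby slices}

For a finite signed measure $\nu$ on $\R^2$ let
\begin{equation}\label{norm}
\|\nu\|_{(r)}=\sup\Bigl\{\int\phi\,\dd\nu:|\phi|\le1,\ |\nabla\phi|\le1/r\Bigr\}.
\end{equation}
Put $\nu_y=L^{-1}\zeta\,e(\cdot,y)\,\dd x$ and
\[
\mathcal O(y,r)=\fint_{B_r(y)}\|\nu_{y'}-\nu_y\|_{(r)}\,\dd y'.
\]

\begin{lemma}\label{Const}
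We have $\sup_{0<r\le1}\int_{B_1}\mathcal O(y,r)\,\dd y\to0$. Moreover, $\nu_y(\R^2)\to\pi\theta$ and $\int\zeta J_x\tu\,\dd x\to\pi d$ in $L^1(B_1)$.
\end{lemma}

\begin{proof}
Write the $y$ components of $\dv S=-f\cdot\dd u$ in coordinates. Since $\int|\nabla u||\nabla_yu|=o(L)$ and the metrics converge, they take the form
\[
\nabla_y(e/L)=\dv_yA+\dv_xA'+b,\qquad A,A',b\to0\text{ in }L^1_{\rm loc}.
\]
Fix $\delta\in(0,1)$. Write $\zeta=\sum_i\psi_i$, where the $\psi_i\ge0$ are smooth, have supports of diameter at most $\delta r$, and satisfy $\sum|\nabla\psi_i|\le C/(\delta r)$. The functions $\rho_i(y)=L^{-1}\int\psi_ie\,\dd x$ satisfy
\begin{gather*}
\nabla\rho_i=\dv\int\psi_iA\,\dd x+\int(\psi_ib-A'\nabla\psi_i)\,\dd x,\\
\|\nu_{y'}-\nu_y\|_{(r)}\le\sum_i|\rho_i(y')-\rho_i(y)|+\delta(\nu_y+\nu_{y'})(\R^2).
\end{gather*}
Cover $B_1$ by balls of radius $r$ whose fourfold dilates have bounded overlap. Apply Lemma \ref{Allard} to each $\rho_i$ on each of these dilates and sum. We get
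\[
\int_{B_1}\mathcal O(y,r)\,\dd y\le C\delta+C_\delta'\int_{D_2\times B_5}(|A|+|A'|+|b|),
\]
with constants independent of $r$. This proves the first claim. The second follows from Lemma \ref{Allard} for $\rho=\sum\rho_i$ with $r=1$, together with (F4). For the third, the functions in question are bounded in $BV$ by \eqref{BV}, and they converge in distributions by (F4) and \eqref{trunc}.
\end{proof}

\subsection{Regular slices}

We call a sequence of points $y=y_\vep\in B_1$ \emph{regular} if $m(y)=O(1)$ and $\calR(y)\to0$. Parts (b) and (c) below are the counterparts of the potential estimate and the energy identity of \cite{PS}.

\begin{lemma}\label{Slice}
Let $y$ be regular. Along a subsequence there are finitely many points $a_i\to0$, non-zero integers $\kappa_i$, and a radius $\varrho=\vep^{1-o(1)}$, such that the limits
\[
s_{il}=\lim\frac{\log|a_i-a_l|}{\log\vep}\in[0,1)\qquad(i\ne l)
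\]
exist and, with $s_{ii}=1$, the following hold on the slice through $y$.
\begin{enumerate}
\item[(a)] If $\phi=\phi_\vep\in C_c^1(D_2)$ and $|\nabla\phi|\le C\vep^{-s}$ for some fixed $s<1$, then $\int\phi J_x\tu=\pi\sum\kappa_i\phi(a_i)+o(1)$.
\item[(b)] $\int_{D_\varrho(a_i)}2V\ge\frac{2\pi}5|\kappa_i|$. Also $\liminf L^{-1}\int_{D_{\vep^s}(a_i)}e>0$ for each $s\in(0,1)$.
\item[(c)] Let $D_r(b)\subset D_1$ with $\log r/\log\vep\to s\in[0,1)$. Suppose that $|a_i-b|=o(r)$ for $i\in I$ and $|a_i-b|\ge2r$ for $i\notin I$. Then
\[
\frac1{\pi L}\int_{D_r(b)}e\to\sum_{i,l\in I}\kappa_i\kappa_l(s_{il}-s).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
By the gradient bound and $m(y)=O(1)$, a maximal $\vep$-separated subset of $\{|u|\le\frac34\}\cap\overline D_{5/2}$ has a bounded number of points. Pass to a subsequence along which the exponents of all their mutual distances converge, and group together the points with exponent $1$. We obtain disjoint discs $D_\varrho(a_i)$, with $\varrho=\vep^{1-o(1)}\ge\vep$ and $s_{il}<1$ for $i\neq l$, outside which $|u|>\frac34$ in $\overline D_{5/2}$. Keep those that meet $\overline D_2$, and let $\kappa_i$ be the degree of $u$ on $\pp D_\varrho(a_i)$. Within $D_2$ the function $J_x\tu$ is supported in these discs. Its integral over the $i$th disc is $\pi\kappa_i$, and its $L^1$ norm is bounded. So we may take the $\kappa_i$ constant, and (a) holds.

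By (F1), on $\{|u|\le\frac34\}$ we have $|J_xu|\le\frac12|\nabla_xu|^2\le(1+o(1))(1-|u|^2)/(2\vep^2)$. The area formula gives
\begin{align*}
(1+o(1))\int_{D_\varrho(a_i)}2V&\ge\int_{D_\varrho(a_i)\cap\{|u|<3/4\}}(1-|u|^2)|J_xu|\\
&\ge|\kappa_i|\int_{D_{3/4}}(1-|z|^2)=\frac{207\pi}{512}|\kappa_i|,
\end{align*}
and $\frac{207}{512}>\frac25$. For $s<1$ close to $1$, the field $j_x$ has circulation $2\pi\kappa_i$ on all circles about $a_i$ with radius between $\varrho$ and $\vep^s$. Since $\calR(y)\to0$, this annulus has energy at least $\pi\kappa_i^2(1-s)L-o(L)$. This proves (b) when $\kappa_i\ne0$. It also shows that $a_i\to0$ in that case, because $\int|x|e=o(L)$.

For (c), let $\mathcal K(x)=x^\perp/(2\pi|x|^2)$. Then
\[
\xi=\Pi\xi+\mathcal K*(\nabla\zeta\times j_x)+\mathcal K*(2\zeta J_x\tu).
\]
The first two terms are $o(\sqrt L)$ in $L^2(D_1)$, since $\calR(y)\to0$. Put $X_i=2\pi\mathcal K(\cdot-a_i)1_{\{|x-a_i|>\vep\}}$. Outside $D_{2\varrho}(a_i)$, the contribution of the $i$th disc to the last term differs from $\kappa_i\zeta(a_i)X_i$ by at most $C\varrho|x-a_i|^{-2}$, which is bounded in $L^2$. Inside $D_{2\varrho}(a_i)$, both fields have squared $L^2$ norm at most $C+C\log(\varrho/\vep)=o(L)$. Here we use that $J_x\tu$ is $O(\vep^{-2})$ and supported in boundedly many discs of radius $\vep$. Discarding the indices with $\kappa_i=0$, we conclude that
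\[
\Bigl\|j_x-\sum\kappa_iX_i\Bigr\|_{L^2(D_1)}=o(\sqrt L).
\]
For $i\notin I$ the field $X_i$ is bounded in $L^2(D_r(b))$, while for $i,l\in I$
\[
\int_{D_r(b)}X_i\cdot X_l=2\pi\log\frac r{\max\{|a_i-a_l|,\vep\}}+O(1).
\]
This gives (c).
\end{proof}

\subsection{Proof of Proposition \ref{Static}}

\noindent{\it Step 1: Choice of a slice.}
By Lemmas \ref{Phase} and \ref{Const}, Chebyshev's inequality and the weak maximal inequality, we can choose a regular $y_0=y_{0,\vep}\in B_{1/2}$ such that
\begin{gather}
\calM m(y_0)+\calM\Bigl(\frac1L\int_{D_3}(e+|f|^2)\dd x\Bigr)(y_0)\le C,\label{good1}\\
\calM\bigl(1_{B_1}\min\{\calR,1\}\bigr)(y_0)\to0,\qquad\int_0^1\mathcal O(y_0,\vep^s)\,\dd s\to0,\label{good2}\\
\nu_{y_0}(\R^2)\to\pi\theta,\qquad\int\zeta J_x\tu(\cdot,y_0)\to\pi d.\label{good3}
\end{gather}
Along a subsequence, $\mathcal O(y_0,\vep^s)\to0$ for almost every $s\in(0,1)$. We call such $s$ \emph{good}.

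Apply Lemma \ref{Slice} to $y_0$. For each $s\in[0,1)$, the relation $s_{il}>s$ is an equivalence relation. The classes for $s=0$ are the \emph{clusters}. For a cluster $I$ set
\[
d_I=\sum_{i\in I}\kappa_i,\qquad\theta_I=\sum_{i,l\in I}\kappa_i\kappa_ls_{il}=\int_0^1\sum_{I'}\Bigl(\sum_{i\in I'}\kappa_i\Bigr)^2\dd s,
\]
where $I'$ runs over the classes of $s_{il}>s$ contained in $I$. The integrand is at least $|d_I|$, and it is positive for $s$ near $1$. Together with \eqref{good3}, part (a), and part (c) for the disc $D_1$, this gives
\begin{equation}\label{sums}
d=\sum_Id_I,\qquad\theta=\sum_I\theta_I,\qquad\theta_I\ge|d_I|,\qquad\theta_I>0.
\end{equation}
In Steps 2 to 4 we prove that
\begin{equation}\label{key}
|d_I|\le1\quad\Longrightarrow\quad\theta_I=|d_I|.
\end{equation}
Suppose instead that some cluster has $|d_I|\le1$ and $\theta_I>|d_I|$. Let $b$ be one of its points, and let $s_0$ be the least positive value among the $s_{il}$. In Steps 2 and 3 we fix a good $s\in(0,s_0)$, put $r=\vep^s$, and write $\mathbf B_s$ for the geodesic ball of radius $r/2$ about $(b,y_0)$.

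\medskip
\noindent{\it Step 2: The energy in $\mathbf B_s$.}
Let $F(s)=\theta_I-s\,d_I^2$, and let $\hat\nu_y$ be the image of $\nu_y$ under $x\mapsto(x-b)/r$. Lemma \ref{Slice}(c), applied to $D_{\lambda r}(b)$ for each fixed $\lambda>0$, shows that $\hat\nu_{y_0}\rightharpoonup\pi F(s)\delta_0$ locally in $\R^2$. Since $s$ is good,
\begin{equation}\label{near}
\fint_{B_r(y_0)}\|\hat\nu_y-\hat\nu_{y_0}\|_{(1)}\,\dd y\to0.
\end{equation}
So the normalized energy measures, rescaled by $r$ about $(b,y_0)$, converge on $\R^2\times B_1$ to $\pi F(s)\,\delta_0\otimes\dd y$. Hence
\begin{equation}\label{energyball}
\frac1{L(r/2)^k}\int_{\mathbf B_s}e\to\pi\omega_kF(s).
\end{equation}

\medskip
\noindent{\it Step 3: The potential in $\mathbf B_s$.}
Fix $\lambda\in(0,\frac12)$. We claim that the proportion of $y\in B_r(y_0)$ for which
\begin{equation}\label{lowV}
\int_{D_{\lambda r}(b)}2V(\cdot,y)<\frac{2\pi}5(|d_I|+2)
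\end{equation}
tends to $0$. Suppose that it is at least $\gamma>0$ along a subsequence. Let
\[
q(y)=\int\zeta\Bigl(\frac{x-b}{\Lambda r}\Bigr)J_x\tu(x,y)\,\dd x.
\]
By \eqref{BV} and \eqref{good1},
\[
\fint_{B_r(y_0)}|q-q(y_0)|\le Cr\,\calM(|\nabla q|)(y_0)\le C/\Lambda.
\]
Fix $\Lambda$ large in terms of $\gamma$. By Chebyshev's inequality, \eqref{good1}, \eqref{good2} and \eqref{near}, there is a regular $y'\in B_r(y_0)$ which satisfies \eqref{lowV} and
\[
|q(y')-q(y_0)|\le1,\qquad\hat\nu_{y'}\rightharpoonup\pi F(s)\delta_0.
\]

Let $a_i'$, $\kappa_i'$ be given by Lemma \ref{Slice} for $y'$. By part (b), $\nu_{y'}$ has a definite amount of mass within distance $o(r)$ of each $a_i'$. So, along a subsequence, $|a_i'-b|/r$ tends either to $0$ or to $\infty$. Let $I'$ be the set of indices of the first kind. By part (a), $q(y')\to\pi\sum_{I'}\kappa_i'$ and $q(y_0)\to\pi d_I$. Therefore $\sum_{I'}\kappa_i'=d_I$.

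By part (b) and \eqref{lowV}, $\sum_{I'}|\kappa_i'|<|d_I|+2$. This sum has the same parity as $d_I$, so it equals $|d_I|$. Thus $I'$ is empty if $d_I=0$, and consists of one vortex of degree $\pm1$ if $|d_I|=1$. In both cases part (c) gives $F(s)=|d_I|(1-s)$. This says that $\theta_I=|d_I|$, contrary to our assumption, and the claim follows. Integrating in $y$ and letting $\lambda\to0$, we obtain
\begin{equation}\label{potball}
\liminf\frac1{(r/2)^k}\int_{\mathbf B_s}2V\ge\frac{2\pi\omega_k}5(|d_I|+2).
\end{equation}

\medskip
\noindent{\it Step 4: Monotonicity.}
Take good exponents $0<s_1<s_2<s_0$. Integrate \eqref{mono} between the radii $\vep^{s_2}/2$ and $\vep^{s_1}/2$, and divide by $L$. By \eqref{good1}, the error terms at radius $\rho$ are at most $C\rho L$, so their total contribution tends to $0$. From \eqref{energyball}, \eqref{potball} and Fatou's lemma we get
\[
d_I^2(s_2-s_1)=F(s_1)-F(s_2)\ge\tfrac25(|d_I|+2)(s_2-s_1).
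\]
This reads $0\ge\frac45$ if $d_I=0$, and $1\ge\frac65$ if $|d_I|=1$. The contradiction proves \eqref{key}.

\medskip
\noindent{\it Step 5: Conclusion.}
By \eqref{sums} and \eqref{key}, every cluster has $d_I\ne0$, and $\theta_I=1$ when $|d_I|=1$. If all clusters have degree $\pm1$, then $\theta$ is a positive integer with $\theta\ge d$ and $\theta\equiv d\pmod2$. Otherwise some cluster has $|d_I|\ge2$, and then
\[
\theta\ge|d_I|+|d-d_I|\ge\max\{d,4-d\}.
\]
In both cases $\theta\in\calD_d$. This proves Proposition \ref{Static}, and with it Theorem \ref{Main}.\qed

\section{Analysis of the parabolic density}\label{Sec:Limit}

With the normalization \eqref{weighted}, a plane of density $\pi$ has parabolic density $\frac14$. The next statement holds at every point of space-time.

\begin{corollary}\label{Gauss}
At each $z\in M\times(0,\infty)$, either $\Theta^P(z)=0$ or $\Theta^P(z)\ge\frac14$. In the open set $\{\Theta^P<\frac12\}$ we have $\nu_*^t=|J^t|=\pi\calH^k\rest\Sigma^t$ for almost every $t$.
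\end{corollary}

\begin{proof}
Suppose that $\mu_*^t$ has a tangent plane at $x$ with density $\Theta_*(x,t)$. By (P1), for small $R$,
\begin{align*}
\frac{\Theta_*(x,t)}{4\pi}&\le\liminf_{\rho\to0}\mathscr G((x,t+\rho^2),\rho)\\
&\le\lim_{\rho\to0}\mathscr G\bigl((x,t+\rho^2),\sqrt{R^2+\rho^2}\bigr)=\mathscr G((x,t),R).
\end{align*}
Thus $\Theta_*\le4\pi\Theta^P$ almost everywhere on $\Sigma^t$, for almost every $t$. The second assertion now follows from Theorem \ref{Main}.

If $\Theta^P(z)<\frac14$, the same inequality holds in a neighbourhood of $z$. By Theorem \ref{Main}, $\nu_*^t$ vanishes in that neighbourhood for almost every $t$. Since $\nabla\Phi_*$ is locally bounded, $\widetilde E_*(z,R)\le CR^2$ for almost every small $R$. Hence $\Theta^P(z)=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Clearing}]
We may assume $\eta>0$. Choose $R_0<1$ with $e^{C_2R_0}\eta+C_1M_0R_0<\frac14$. If the assertion fails for some $\sigma,T,R$, there are solutions with $\vep\to0$ and points $x_\vep\to x$ such that $\Evep((x_\vep,T),R)\le\eta L$ and $|u(x_\vep,T)|<1-\sigma$. Pass to a limit as in Theorem A. Then $\Theta^P(x,T)\le\mathscr G((x,T),R)<\frac14$, so $\Theta^P(x,T)=0$ by Corollary \ref{Gauss}. For a small fixed $R'$ it follows that $\Evep((x_\vep,T),R')\le\eta_\sigma L$ when $\vep$ is small. This contradicts (P2).

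For sharpness, take the solutions of Theorem \ref{Examples} with $d=\theta=1$, and let $x\in\Gamma^T$. Then $\widetilde E_*((x,T),R)\to\frac14$ as $R\to0$. Since $x$ lies in the support of $J^T$, \eqref{trunc} provides points $x_\vep\to x$ with $|u(x_\vep,T)|\le\frac12$. So the implication fails when $\eta>\frac14$, $\sigma<\frac12$ and $R$ is small.
\end{proof}

\section{Solutions with prescribed density}\label{Sec:Examples}

Let $M$ be closed or equal to $\R^N$. Assume that it contains an open set
\[
U=\Omega\times\bbS^1\times Y,\qquad g=\lambda_0(x)^2|\dd x|^2+\lambda_1(x)^2\dd\vphi^2+\lambda_2(x)^2g_Y,
\]
where $\Omega=D_1\subset\C$ and $Y$ is a closed connected manifold of dimension $N-3$. Assume also that the rotations of $\bbS^1$, and a transitive group of isometries of $Y$, extend to isometries of $M$. Rectangular tori have this form. So do $\R^N=\R^2\times\R^{N-2}$ and $\bbS^N\subset\R^2\times\R^{N-2}\times\R$, using the action of $SO(2)\times SO(N-2)$ and isothermal coordinates on the orbit space. For $N=3$, $Y$ is a point.

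Let $\Gamma_p=\{p\}\times\bbS^1\times Y$, let $A(p)$ be its volume, and let $[\Gamma_p]$ be the pullback to $U$ of $\delta_p\,\dd x^1\wedge\dd x^2$. The family $\Gamma_{p(t)}$ moves by mean curvature exactly when
\begin{equation}\label{ODE}
\dot p=-\nabla\log A(p),
\end{equation}
with the gradient taken in the metric $\lambda_0^2|\dd x|^2$.

\begin{proposition}\label{Helix}
Let $p_0,\dots,p_n\colon[0,T]\to\Omega$ be distinct solutions of \eqref{ODE} and let $\alpha\in(0,1)$. Let $(d_0,\theta_0)=(2,2+2\alpha)$ and $(d_i,\theta_i)=(\pm1,1)$ for $i\ge1$, with $\sum d_i=0$. Then there are solutions of \ref{PGL} such that, uniformly in $t\in[0,T]$,
\[
\mu_\vep^t\rightharpoonup\pi\sum\theta_i\calH^k\rest\Gamma_{p_i(t)},\qquad Ju_\vep(\cdot,t)\to\pi\sum d_i[\Gamma_{p_i(t)}],
\]
and the total masses $\mu_\vep^t(M)$ converge to those of the limits. The same holds if the index $0$ is omitted throughout.
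\end{proposition}

The proof occupies the next four subsections. Fix $R>0$ so that for each $t$ the discs $D_{6R}(p_i(t))$ are disjoint and contained in $\Omega$. Let $\chi_i(x,t)$ be a smooth cutoff equal to $1$ on $D_{4R}(p_i(t))$ and supported in $D_{5R}(p_i(t))$.

\subsection{A family of initial data}

For $c\in\C$ with $|c|\le1/L$, set
\begin{gather*}
K=\lceil\vep^{-\alpha}\rceil,\qquad\rho=\frac1{KL},\qquad\sigma=\sqrt{|c|+\rho^2},\qquad\delta=\frac{\vep\sigma}L,\\
h(\vphi)=c+\rho^2e^{iK\vphi},\qquad P(x,\vphi)=(x-p_0(0))^2-h(\vphi).
\end{gather*}
The zero set of $P$ is a double helix when $c=0$, and a pair of almost parallel curves when $|c|=1/L$. Let $G(z)=z/\max\{|z|,1\}$. For $i\ge1$ let $G_i(x)$ be $G((x-p_i(0))/\vep)$ if $d_i=1$, and its conjugate if $d_i=-1$.

The function $P\prod_{i\ge1}(x-p_i(0))^{d_i}$ is rational in $x$ and tends to $1$ at infinity. Its zeros and poles lie in a fixed disc $D_{R_1}$ with $R_1<1$. Outside that disc it has an argument vanishing at infinity. Let $\psi$ be this argument multiplied by a fixed cutoff, which vanishes near $\overline D_{R_1}$ and equals $1$ near $\pp\Omega$. Then
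\[
u_c^0=e^{-i\psi}\,G(P/\delta)\prod_{i\ge1}G_i
\]
equals $1$ near $\pp\Omega$, and we extend it by $1$ to $M$. We have $|u_c^0|\le1$ and $|\nabla u_c^0|\le CL/\vep$.

Let $u_c$ be the solution with this initial datum. It satisfies the same two bounds, by the maximum principle and, for $t\le\vep^2$, Duhamel's formula. By uniqueness, on $U$ it does not depend on the variable in $Y$ and it has period $2\pi/K$ in $\vphi$. For fixed $\vep$, the map $(c,t)\mapsto u_c(\cdot,t)$ is continuous into $L^2_{\rm loc}$. Define
\[
\vartheta_i(c,t)=\frac1{\pi LA(p_i(t))}\int_U\chi_i^2\,e_\vep(u_c(\cdot,t)).
\]

\begin{lemma}\label{Data}
Uniformly in $c$, the energy of $u_c^0$ is $O(1)$ outside any fixed neighbourhood of $\bigcup\Gamma_{p_i(0)}$. Moreover $\vartheta_i(c,0)\le\theta_i+o(1)$, and $\vartheta_0(c,0)\le2+o(1)$ if $|c|=1/L$.
\end{lemma}

\begin{proof}
The first claim and the bounds for $i\ge1$ are immediate. Near $p_0(0)$, the map $u_c^0$ is $G(P/\delta)$ times a unimodular function with bounded gradient. So it suffices to estimate the energy of $G(P/\delta)$. The map $x\mapsto P$ is holomorphic and two-to-one. Hence, for each $\vphi$,
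\[
\frac12\int_\Omega|\nabla_xG(P/\delta)|^2\dd x\le2\pi\log\frac1\delta+C=2\pi L+2\pi\log\frac1\sigma+o(L).
\]
Both $|\pp_\vphi G(P/\delta)|^2$ and $V_\vep(G(P/\delta))$ are at most $\sigma^2L^{-2}\max\{|P|,\delta\}^{-2}$. Changing variables to $P$,
\begin{align*}
\int_0^{2\pi}\!\!\int_\C\frac{\dd x\,\dd\vphi}{\max\{|P|,\delta\}^2}&=\int_0^{2\pi}\!\!\int_\C\frac{\dd P\,\dd\vphi}{2|P+h|\max\{|P|,\delta\}^2}\\
&\le\int_0^{2\pi}\frac{CL\,\dd\vphi}{|h|+\delta}\le\frac{CL^2}{\sigma^2}.
\end{align*}
The last step uses $|h|\ge\frac12\sigma^2|\sin(K\vphi-\arg c)|$. So these two terms contribute $O(1)$. Finally, $\sigma\ge\rho=\vep^{\alpha+o(1)}$ for all $c$, and $\sigma\ge L^{-1/2}$ if $|c|=1/L$.
\end{proof}

\subsection{Evolution of the densities}

The proof of the next lemma begins with the squared distance argument of \cite{JS1,Lin}.

\begin{lemma}\label{Evol}
Uniformly in $c$ and in $0\le t\le t'\le T$:
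\begin{enumerate}
\item[(i)] the energy of $u_c(\cdot,t)$ is $o(L)$ at any fixed distance from $\bigcup\Gamma_{p_i(t)}$;
\item[(ii)] $\vartheta_i(c,t')\le\vartheta_i(c,t)+o(1)$;
\item[(iii)] $Ju_c(\cdot,t)\to\pi\sum d_i[\Gamma_{p_i(t)}]$, and $\vartheta_i(c,t)\ge|d_i|-o(1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
On $U$ write $\nabla=\nabla^h+\nabla^v$, with $\nabla^v$ tangent to the fibres $\Gamma_x$. Let $\phi$ be a smooth function on $M\times[0,T]$ which equals $\frac12\dist(\cdot,\Gamma_{p_i(t)})^2$ near each $\Gamma_{p_i(t)}$, is positive elsewhere, and is constant outside $U$. Near $\Gamma_{p_i(t)}$ we have $\Delta\phi=\Delta_\Omega\phi+\langle\nabla\log A,\nabla\phi\rangle$. So \eqref{ODE} gives $\pp_t\phi-\Delta\phi=-2+O(\phi)$. The Hessian of $\phi$ is block diagonal there, with horizontal block $g+O(\phi)$ and vertical block $O(\sqrt\phi)$. By \eqref{local} and \eqref{stress},
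\begin{align*}
\frac{\dd}{\dd t}\int\phi e&\le\int\bigl((\pp_t\phi-\Delta\phi)e+\nabla^2\phi(\nabla u,\nabla u)\bigr)\\
&\le C\int\phi e-\frac12\int_U|\nabla^vu|^2.
\end{align*}
Lemma \ref{Data} and Gronwall's inequality give
\begin{equation}\label{conc}
\sup_{t\le T}\int\phi e+\int_0^T\!\!\int_U|\nabla^vu|^2=o(L),
\end{equation}
which proves (i).

For (ii), let $H=\dot p_i$ and $E=\int\chi_i^2e$. Choose a smooth field $Z(x,t)$ on $\Omega$, supported where $\chi_i=1$, with $Z=H$ and $\nabla^\Omega Z=\frac12H\otimes H$ at $p_i(t)$. Lift it horizontally to $U$. Below, $\mathrm{err}$ denotes terms which are $o(L)$ in $L^1(0,T)$. By \eqref{conc}, the terms of \eqref{local} containing derivatives of $\chi_i$ are of this kind. Since $-\chi_i^2|\pp_tu|^2\le2\pp_tu\cdot\nabla_Zu+|\nabla_Zu|^2$, \eqref{stress} gives
\[
E'\le\int\bigl(2e\dv Z-(\dd u\otimes\dd u):(2\nabla Z-Z\otimes Z)\bigr)+\mathrm{err}.
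\]
On $\Gamma_{p_i(t)}$ we have $2\dv Z=|H|^2+2\langle\nabla\log A,H\rangle=-|H|^2$, and $2\nabla Z-Z\otimes Z$ has only a vertical block. So $E'\le-|H|^2E+\mathrm{err}$, again by \eqref{conc}. Since $\frac{\dd}{\dd t}A(p_i)=-|H|^2A(p_i)$, (ii) follows.

For (iii), apply Lemma \ref{Jac} along an arbitrary sequence $c=c_\vep$. By (i), (P3) and the constancy theorem, $J^t=\pi\sum n_i(t)[\Gamma_{p_i(t)}]$ with integers $n_i(t)$. These are continuous in $t$, and $n_i(0)=d_i$ by construction. The lower bound on $\vartheta_i$ follows from (P3).
\end{proof}

\subsection{Loss of energy forces separation}

Let $\zeta_t(x)=\zeta((x-p_0(t))/R)$, and consider the averaged Jacobian
\[
\mathcal J(c,t)=\frac{\zeta_t}\pi\fint_{\bbS^1}J_xu_c(\cdot,\vphi,t)\,\dd\vphi
\]
as a measure on $\C$. We write $\|\cdot\|$ for the norm $\|\cdot\|_{(1)}$ of \eqref{norm}. For planar maps $w,w'$ we have $Jw-Jw'=\frac12\curl((w-w')\times\nabla(w+w'))$. Hence, with norms taken over $D_{4R}(p_0(t))$,
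\begin{equation}\label{Jdiff}
\|\zeta_t(Jw-Jw')\|\le C\|w-w'\|_{L^2}(\|\nabla w\|_{L^2}+\|\nabla w'\|_{L^2}).
\end{equation}
In particular $\mathcal J$ is continuous in $(c,t)$ for fixed $\vep$. We say that $(c,t)$ is \emph{split by} the points $a,b$ if
\[
0<|a-b|<1\qquad\text{and}\qquad\|\mathcal J(c,t)-\delta_a-\delta_b\|<|a-b|/100.
\]

\begin{lemma}\label{Split}
If $\limsup\vartheta_0(c_\vep,t_\vep)<2+2\alpha$, then $(c_\vep,t_\vep)$ is split for all small $\vep$.
\end{lemma}

\begin{proof}
Choose $0<\beta<\gamma<\alpha$ with $\limsup\vartheta_0<2+2\beta$. Write $t=t_\vep$, $p=p_0(t)$ and $D=D_{4R}(p)$. The Dirichlet integral in $x$ is conformally invariant. So, by Lemma \ref{Evol}(i) and Chebyshev's inequality, some slice $w=u_c(\cdot,\vphi,t)$ satisfies
\begin{equation}\label{slicew}
\begin{gathered}
\frac12\int_D|\nabla w|^2\le\pi(2+2\beta)L,\qquad\int_DV_\vep(w)\le CL,\\
\int_D|x-p|^2|\nabla w|^2=o(L).
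\end{gathered}
\end{equation}
By periodicity and the energy bound, any two slices differ by at most $C\sqrt L/K$ in $L^2(D)$. So \eqref{Jdiff} gives
\begin{equation}\label{avg}
\|\mathcal J-\pi^{-1}\zeta_tJw\|\le CL\vep^\alpha.
\end{equation}

Since $|\nabla w|\le CL/\vep$, around each point with $|w|\le1-1/L$ there is a disc of radius comparable to $\vep/L^2$ on which $\int V_\vep(w)\ge C^{-1}L^{-6}$. Therefore the set of such points in $D$ is covered by at most $CL^7$ discs of radius $\vep$. Grow these discs by (P4), from total radius $r_0\le C\vep L^7$ up to $1/L$. Choose a circle about $p$, of radius between $2R$ and $3R$, which misses all discs of $\calB(1/L)$. From now on we keep only the discs inside this circle.

For $B\in\calB(r)$ let $x_B$ be its centre and $d_B$ the degree of $w$ on $\pp B$. By \eqref{trunc}, $J\tilde w$ vanishes outside the discs within the circle and has $L^1$ norm $O(L)$. Also $\int_BJ\tilde w=\pi d_B$. Hence
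\begin{equation}\label{Jballs}
\Bigl\|\pi^{-1}\zeta_tJw-\sum_{B\in\calB(r)}d_B\zeta_t(x_B)\delta_{x_B}\Bigr\|\le CrL.
\end{equation}
The annuli swept out by the growing discs are disjoint, and $|w|\ge1-1/L$ on them. Bounding the energy on each circle by the degree, we get
\begin{equation}\label{growth}
\frac12\int_D|\nabla w|^2\ge\pi\Bigl(1-\frac1L\Bigr)^2\int_{r_0}^{1/L}Q(r)\frac{\dd r}r,\qquad Q(r)=\sum_{B\in\calB(r)}d_B^2.
\end{equation}
A disc $B\in\calB(r)$ with $d_B\ne0$ contains a disc of non-zero degree at every earlier stage. So it carries Dirichlet energy at least $(\pi-o(1))\log(r/r_0)$. By \eqref{slicew}, for $r\ge\vep^\gamma$ all such discs lie within $o(1)$ of $p$, where $\zeta_t=1$. Now \eqref{avg}, \eqref{Jballs} with $r=\vep^\gamma$, and Lemma \ref{Evol}(iii) show that $\sum d_B=2$. This sum does not depend on $r$.

It follows that $Q(r)$ is an even integer and $Q(r)\ge2$. Equality holds exactly when two discs have degree $1$ and all others have degree $0$. Let $\mathcal S=\{r\in[\vep^\gamma,1/L]:Q(r)=2\}$. From \eqref{slicew} and \eqref{growth},
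\[
(2+2\beta)L\ge2L+2\Bigl(\gamma L-\int_{\mathcal S}\frac{\dd r}r\Bigr)-o(L).
\]
So $\mathcal S$ has logarithmic measure at least $(\gamma-\beta)L-o(L)$. In particular it contains radii $r_1,r_2$ with $r_2\ge L^9r_1$.

Let $a,b$ be the centres of the two discs of degree $1$ in $\calB(r_1)$. They lie in different discs of $\calB(r_2)$, since otherwise $Q(r_2)=4$. Each disc of $\calB(r_1)$ has radius at least $\vep r_1/r_0$. So the last statement of (P4) gives
\[
|a-b|\ge\vep r_2/r_0\ge C^{-1}L^2r_1.
\]
On the other hand, \eqref{avg} and \eqref{Jballs} give $\|\mathcal J-\delta_a-\delta_b\|\le CLr_1$, because $r_1\ge\vep^\gamma\ge\vep^\alpha$. Thus $a,b$ split $(c,t)$ for small $\vep$.
\end{proof}

\subsection{The winding number argument}

\begin{lemma}\label{Degree}
For each small $\vep$ there is $c_\vep$ such that $(c_\vep,T)$ is not split.
\end{lemma}

\begin{proof}
We first show that if $a,b$ and $a',b'$ split the same point, then
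\begin{equation}\label{angle}
\operatorname{Re}\frac{(a'-b')^2}{(a-b)^2}>0.
\end{equation}
We may assume $\ell=|a-b|\ge|a'-b'|$. Then $\|\delta_a+\delta_b-\delta_{a'}-\delta_{b'}\|<\ell/50$. Testing with $(\ell/50-|x-a|)_+$ shows that one of $a',b'$ is within $\ell/50$ of $a$. In the same way, the other is within $\ell/50$ of $b$. So $a'-b'=\pm(a-b)(1+z)$ with $|z|<\frac1{25}$, and \eqref{angle} follows.

Consider the topological disc
\[
\mathcal Z=\bigl(\{|c|=1/L\}\times[0,T]\bigr)\cup\bigl(\{|c|\le1/L\}\times\{T\}\bigr),
\]
whose boundary is $\{|c|=1/L\}\times\{0\}$. For small $\vep$, all points of its first part are split, by Lemmas \ref{Data}, \ref{Evol}(ii) and \ref{Split}. Suppose that all points of the second part are split as well. A pair that splits a point also splits all nearby points. So $\mathcal Z$ has a finite open cover such that a single pair $a_j,b_j$ splits all points of the $j$th set. With a subordinate partition of unity $\psi_j$, define the continuous function
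\[
\Psi=\sum_j\psi_j\,(a_j-b_j)^2.
\]
By \eqref{angle}, $\operatorname{Re}(\Psi(c,t)/(a-b)^2)>0$ whenever $a,b$ split $(c,t)$. In particular $\Psi$ does not vanish on $\mathcal Z$.

Now let $|c|=1/L$ and $t=0$. In each slice, on the support of $\zeta_0$, we have $|u_c^0|=1$ outside the two discs of radius $\vep^\alpha$ about $p_0(0)\pm\sqrt c$. The degree around each disc is $1$. Hence $\mathcal J(c,0)$ is within $CL\vep^\alpha$ of the sum of the Dirac masses at these two points, and they split $(c,0)$. Therefore $\operatorname{Re}(\Psi(c,0)/c)>0$, and $\Psi$ has winding number $1$ on $\pp\mathcal Z$. This is impossible for a function without zeros on a disc.
\end{proof}

\begin{proof}[Proof of Proposition \ref{Helix}]
Take $u_\vep=u_{c_\vep}$ with $c_\vep$ from Lemma \ref{Degree}. Lemma \ref{Split}, applied to subsequences, gives $\liminf\vartheta_0(c_\vep,T)\ge2+2\alpha$. Together with Lemmas \ref{Data} and \ref{Evol}, this shows that $\vartheta_i(c_\vep,t)\to\theta_i$ uniformly on $[0,T]$, for every $i$.

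Any limit of $\mu_\vep^{t_\vep}$ with $t_\vep\to t$ is supported on $\bigcup\Gamma_{p_i(t)}$. It is invariant under the transitive group of $Y$. It is also invariant under all rotations of $\bbS^1$, because $K\to\infty$. So it is a constant multiple of $\calH^k$ on each $\Gamma_{p_i(t)}$, and the constant is $\pi\theta_i$. The statements on Jacobians and total masses follow from Lemma \ref{Evol}.

If the index $0$ is omitted, we leave out the factors $P$ and $G(P/\delta)$. Then Lemmas \ref{Data} and \ref{Evol} suffice.
\end{proof}

\subsection{Proof of Theorem \ref{Examples}}

Let $p,q\colon[0,T]\to\Omega$ be any two distinct solutions of \eqref{ODE}, and put $\Gamma^t=\Gamma_{p(t)}$ and $\widehat\Gamma^t=\Gamma_{q(t)}$. Given $\theta\in\calD_d$, write
\[
\theta=d+2l+2\alpha,\qquad l\in\{0,1,2,\dots\},\quad\alpha\in[0,1).
\]
Place $d$ points of degree $-1$ near $q(0)$. Near $p(0)$, place $l$ points of degree $-1$ and $d+l$ points of degree $+1$, all distinct. If $\alpha>0$, the definition of $\calD_d$ implies $d+l\ge2$. In that case replace two of the positive points by a single point with $(d_0,\theta_0)=(2,2+2\alpha)$.

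The degrees near $p(0)$ sum to $d$, the densities near $p(0)$ sum to $\theta$, and the total degree is $0$. Apply Proposition \ref{Helix} to the solutions of \eqref{ODE} starting at these points. Now let the starting points tend to $p(0)$ and $q(0)$. Their trajectories converge to $p$ and $q$ uniformly on $[0,T]$, and the limiting total masses stay bounded. A diagonal sequence therefore satisfies \eqref{H0} and has the required limits.\qed

\end{document}
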